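\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
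\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\nn}{\mathbf n}
\newcommand{\ww}{\mathbf w}
\newcommand{\pp}{\mathsf p}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\title{BPS cohomology from tropical disks and toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cheung and Mandel wrote the quantum DT-invariants of a quiver with genteel potential as signed, rationally weighted counts of tropical ribbons. We lift their formula to an isomorphism of monodromic mixed Hodge structures which holds for every quiver and every potential. The BPS cohomology is a direct sum over tropical disks, whose legs carry attractor BPS cohomology and whose vertices carry the intersection cohomology of toric Fano varieties. The signs and multiple cover contributions in the original formula come from characters of symmetric groups. As an application, we prove the conjecture of Davison and Mandel that scattering preserves Lefschetz type, and we deduce that the Laurent coefficients of quantum theta functions are of Lefschetz type.
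\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Donaldson-Thomas (DT) invariants of a quiver with potential can be arranged into a scattering diagram \cite{WCS,Bri}, and scattering diagrams can be computed by counting tropical curves. Cheung and Mandel \cite{CM} used these facts to write the quantum DT-invariants of a quiver with genteel potential as sums over tropical ribbons. Arg\"uz and Bousseau \cite{AB1} later allowed arbitrary potentials by taking the attractor invariants as input. Both results are identities between rational functions. The invariants which they compute come from cohomology groups \cite{DMei}, and here we give a tropical formula for the groups themselves.

\subsection{BPS cohomology from tropical disks}\label{IntroMain}

Let $Q$ be a finite quiver, possibly with loops and $2$-cycles, and let $W$ be a finite potential. Write $a_{ij}$ for the number of arrows from $i$ to $j$. Let $N=\Z^{Q_0}$, with basis $\{e_i\}$, let $N^+$ be the set of nonzero dimension vectors, and let $M_\R=\Hom(N,\R)$. As in \cite{CM}, set
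\[
\chi(e_i,e_j)=\delta_{ij}-a_{ij},\qquad B(m,n)=\chi(m,n)-\chi(n,m),\qquad p^*(n)=B(\cdot,n).
\]
A point $\theta\in d^\perp\subset M_\R$ is \textbf{general} if the only elements of $N$ which it kills are those in $\Q d$.

Summed over ribbon structures, the formula of \cite[Thm.~1.1]{CM} reads as follows. If $Q$ has no loops or $2$-cycles and $(Q,W)$ is genteel over the quantum torus, then
\begin{equation}\label{CMformula}
\mathcal I_t(\log 1_{\mathrm{ss}}(\theta))=\frac{1}{t-t^{-1}}\sum_{\ww}\frac{N^{\trop}_\ww(\theta)}{|\Aut(\ww)|}\prod_{i,j}\frac{(-1)^{w_{ij}-1}}{w_{ij}[w_{ij}]_t}\;z^{\sum w_{ij}e_i}.
\end{equation}
Here $[c]_t=(t^c-t^{-c})/(t-t^{-1})$, and $\ww=(w_{ij})$ consists of one partition for each $i\in Q_0$. The polynomial $N^{\trop}_\ww(\theta)$ counts generically perturbed trivalent disks with legs $w_{ij}p^*(e_i)$ and endpoint near $\theta$, each with weight $\prod_V[\Mult(V)]_t$.

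The left side of \eqref{CMformula} is determined by the Serre polynomials of the \textbf{BPS cohomology} groups $\BPS^\theta_d$. These are finite-dimensional graded monodromic mixed Hodge structures, cf.\ \S\ref{Prelim}. For general $\theta\in d^\perp$ near $p^*(d)$, the group $\BPS_d^\theta$ does not depend on $\theta$ up to isomorphism. It is then called the \textbf{attractor} BPS cohomology and denoted $\BPS^*_d$.

Our tropical disks are not perturbed, so their vertices have arbitrary valence and their edges may overlap. For $n\in N^+$ and $x\in n^\perp$, we define the set $\fT_n(x)$ of disks of \textbf{charge} $n$ with endpoint $x$ recursively. An element $h$ is one of the following:
\begin{itemize}
\item the \textbf{leg} $x+\R_{\geq0}\,p^*(n)$, labelled by $n$;
\item an edge from $x$ to a \textbf{vertex} $y=x+sp^*(n)$ with $s>0$, together with a multiset of branches $h_i\in\fT_{n_i}(y)$, $1\le i\le k$. Here the $n_i\in N^+\cap y^\perp$ sum to $n$ and are not all parallel.
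\end{itemize}
Given $\nn=(n_1,\dots,n_k)$, let $Q_\nn$ be the quiver on $\{1,\dots,k\}$ with $\max(B(n_j,n_i),0)$ arrows from $i$ to $j$. Consider the polytope of non-negative flows on $Q_\nn$ which have the same net outflow at each vertex as the constant flow $1$. Let $X_\nn$ be the corresponding projective toric variety. For $k=2$ this is $\PP^{|B(n_1,n_2)|-1}$. Write $\IH(X)_{\vir}=\IH^*(X,\Q)\otimes\LL^{-\dim X/2}$ for intersection cohomology centered in degree $0$.

Now set $H(h)=\BPS^*_n$ if $h$ is a leg, and otherwise set
\begin{equation}\label{Hh}
H(h)=\big(\IH(X_\nn)_{\vir}\otimes\sgn\otimes H(h_1)\otimes\dots\otimes H(h_k)\big)^{\Sigma(h)}.
\end{equation}
Here $\Sigma(h)\subset\fS_k$ is the group permuting equal branches. It acts on $X_\nn$ through automorphisms of $Q_\nn$, trivially on the Tate twist, and on the remaining factors by the Koszul sign rule.

\begin{thm}\label{MainIntro}
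For every quiver with potential, every $d\in N^+$, and every general $\theta\in d^\perp$, the set $\fT_d(\theta)$ is finite and there is an isomorphism of graded monodromic mixed Hodge structures
\[
\BPS^\theta_d\;\cong\bigoplus_{h\in\fT_d(\theta)}H(h).
\]
\end{thm}

We deduce this from an isomorphism of Hodge modules which does not involve $W$ (Theorem \ref{MainSheaf}). One consequence is that all the groups $\BPS_d^\theta$ are pure (or of Tate type) if and only if all the groups $\BPS_d^*$ are.

Suppose for the rest of this subsection that $Q$ has no loops, so that $\BPS^*_{e_i}=\Q$. Call a disk \textbf{simple} if each of its legs has charge $e_i$ for some $i$. Let $T^\theta_d$ be the sum of the $H(h)$ over the simple disks $h\in\fT_d(\theta)$. It depends on $(Q,W)$ only through $B$.

\begin{cor}\label{Summand}
For every potential, $T^\theta_d$ is a direct summand of $\BPS^\theta_d$. The two agree for all $d$ and $\theta$ if and only if $\BPS^*_n=0$ for all $n\notin\{e_i\}$. This holds if $(Q,W)$ is genteel. For nilpotent representations, it also holds if $Q$ is $2$-acyclic with a green-to-red sequence and $W$ is non-degenerate.
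\end{cor}

We next explain how \eqref{CMformula} fits in. If the legs of the simple disks are numbered before summing, one obtains a graded representation $\TT^\theta_d$ of $\fS_d=\prod_i\fS_{d_i}$ with $T_d^\theta=(\TT_d^\theta\otimes\sgn)^{\fS_d}$, cf.\ \S\ref{CharSect}. The conjugacy classes of $\fS_d$ are indexed by the weight vectors $\ww$ with $\sum w_{ij}e_i=d$.

\begin{thm}\label{CharIntro}
If $\sigma\in\fS_d$ has cycle type $\ww$ and $\gcd(w_{ij})=1$, then its graded trace is
\[
\tr(\sigma\,|\,\TT^\theta_d)=\frac{N^{\trop}_\ww(\theta)}{\prod_{i,j}[w_{ij}]_t}.
\]
\end{thm}

Proposition \ref{CharProp} treats all cycle types. The hypothesis of \cite{CM} says that $\BPS_n^*$ has Serre polynomial zero for $n\notin\{e_i\}$, and then only simple disks contribute to the Serre polynomial in Theorem \ref{MainIntro}. Formula \eqref{CMformula} is what results from computing their contribution as an inner product with the sign character.

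\subsection{Scattering preserves Lefschetz type}

A Laurent polynomial is of \textbf{Lefschetz type} if it is a finite sum of quantum integers $[c]_t$ with $c\geq1$. Davison and Mandel \cite{DMan} proved that scattering preserves positivity of coefficients. They conjectured that it also preserves Lefschetz type, and that quantum theta functions have coefficients of this type. The problem is listed as open in \cite[\S3]{Dav2}. For quantum cluster monomials the Lefschetz property is due to Davison \cite{Dav1}. In the following, $\EE$ is the plethystic quantum dilogarithm \eqref{Edef}.

\begin{thm}\label{LefIntro}
Consider a consistent quantum scattering diagram whose incoming walls are hyperplanes $n^\perp$ with functions $\EE(f_nz^n)$, where each $f_n$ is of Lefschetz type. Then the function at any general point $\theta$ is $\EE(\sum_d\Omega_d^\theta z^d)$ with each $\Omega^\theta_d$ of Lefschetz type. The coefficient of every broken line is also of Lefschetz type. In particular, all Laurent coefficients of the quantum theta functions of a skew-symmetric quantum cluster algebra are of Lefschetz type.
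\end{thm}

\subsection{Motivation and earlier work}

Our disks are the attractor trees of \cite{DeMo,WCS,AB2}. Formulas for numerical DT-invariants in terms of attractor invariants were conjectured in \cite{AP,MP} and proved in \cite{AB1,Moz}. See \cite{LMY} for a Hall algebra formula in the acyclic case. These formulas concern rational or stacky invariants, and passing from those to BPS invariants introduces signs and denominators. So they do not give a direct sum decomposition. The positivity theorem of \cite{DMan} does concern BPS invariants, and it can be used to bound Betti numbers as in Corollary \ref{Summand}. Its proof is an induction which splits the input into monomials in $t$, and this loses both the Hodge structures and the Lefschetz symmetry.

The main new ingredient here is a subtraction-free form of the rank two wall-crossing formula, valid over any $\lambda$-ring (Theorem \ref{Vertex}). Its proof uses two known ideas. The first is to realize rank two scattering by an acyclic quiver \cite{Rei2,Bou}. The second is abelianization, as in \cite{ES} and in the Manschot-Pioline-Sen formula \cite{MPS,RSW}. Filippini and Stoppa \cite{FS} linked the latter to refined tropical counts for bipartite quivers, and \cite[\S1.3]{CM} suggests that such a link should exist in general. Theorem \ref{CharIntro} provides one.

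The isomorphism in Theorem \ref{MainIntro} comes from semisimplicity and is not canonical. One would like to lift it further to a semiorthogonal decomposition of derived categories, but we do not prove this.

\subsection{Outline of the paper}

In \S\ref{BPSSect} we recall BPS cohomology and state the results of Davison and Meinhardt which we use. In \S\ref{ScatSect} we set up scattering diagrams over $\lambda$-rings and discuss genteel potentials. We prove the vertex formula in \S\ref{AbSect}-\ref{VertexSect}, the main theorem in \S\ref{MainSect}, and the character formula in \S\ref{CharSect}. Theorem \ref{LefIntro} is proved in \S\ref{ThetaSect}.

\section{The BPS cohomology of a quiver with potential}\label{BPSSect}

\subsection{Preliminaries on moduli spaces and Hodge modules}\label{Prelim}

For a dimension vector $d$, let $|d|=\sum d_i$, and let $\Rep_d$ be the space of representations of $Q$, acted on by $\GL_d$. A representation $E$ is $\theta$-semistable if $\theta(E)=0$ and $\theta(E')\le0$ for all $E'\subset E$. Let $\cM_d^\theta$ be the coarse moduli space of $\theta$-semistable representations. It depends only on the signs of $\theta$ on finitely many vectors, so $\theta$ need not be rational. Semisimplification is a projective morphism $\pi:\cM^\theta_d\to\cM^0_d$.

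We use monodromic mixed Hodge modules as in \cite[\S2-3]{DMei}. The half Tate twist $\LL^{1/2}$ is one-dimensional, of weight $1$ and cohomological degree $1$. If $\cM_d^\theta$ has a stable point, let $\mathcal{IC}^\theta_d$ be its intersection complex, normalized to be perverse and of weight zero. Otherwise let $\mathcal{IC}^\theta_d=0$. Let $\varphi_W$ be the monodromic vanishing cycle functor of $\Tr(W)$, summed over the critical values if there are several. For general $\theta\in d^\perp$, define
\[
\BPS_d^\theta=H_c^*(\cM_d^\theta,\varphi_W\mathcal{IC}_d^\theta).
\]
This is dual to the group so denoted in \cite{DMei}. One may also restrict $\varphi_W\mathcal{IC}_d^\theta$ to the nilpotent representations before taking cohomology. Unless stated otherwise, our results hold for both versions.

Let $\cC_Q$ be the category of finite direct sums of shifts $\mathcal F[-i]$, where $\mathcal F$ is a pure monodromic Hodge module of weight $i$ on some $\cM_d^0$. Morphisms are taken degree by degree, so $\cC_Q$ is semisimple. The direct sum maps $\cM_d^0\times\cM^0_e\to\cM^0_{d+e}$ are finite, and convolution along them makes $\cC_Q$ a symmetric monoidal category. We write its product as $\otimes$. By the Thom-Sebastiani theorem, the functor
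\[
\Phi_W=H_c^*\Big(\bigsqcup_d\cM_d^0,\;\varphi_W(\cdot)\Big)
\]
is symmetric monoidal, and so is its nilpotent version. See \cite[\S3]{DMei} for these facts. By the decomposition theorem, $\cP_d^\theta:=\pi_*\mathcal{IC}_d^\theta$ is an object of $\cC_Q$. Vanishing cycles commute with proper direct images, so
\begin{equation}\label{PhiP}
\Phi_W(\cP^\theta_d)\cong\BPS^\theta_d.
\end{equation}

\subsection{Integrality and wall-crossing}

Consider the stack of $d$-dimensional representations of $Q$ which are semistable for the slope $\theta(\cdot)/|\cdot|$. Push the constant sheaf $\LL^{\chi(d,d)/2}$ forward to $\cM^0_d$ with compact supports, and let $\cA_d^\theta$ be the total cohomology. It is pure and bounded above. The following is Verdier dual to the case $W=0$ of \cite[Thms.~A and B]{DMei}.

\begin{thm}[Davison-Meinhardt]\label{DMthm}
For every $\theta\in M_\R$,
\[
\cA^0_d\cong\bigoplus \LL^{\sum_{i<j}B(d^i,d^j)/2}\otimes\cA^\theta_{d^1}\otimes\dots\otimes\cA^\theta_{d^s},
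\]
where the sum is over decompositions $d=d^1+\dots+d^s$ with strictly decreasing slopes. If $\theta$ is general, then
\[
\bigoplus_{\theta(d)=0}\cA^\theta_d\cong\Sym\Big(\bigoplus_{d\in N^+\cap\theta^\perp}\cP^\theta_d\otimes\big(\LL^{-1/2}\oplus\LL^{-3/2}\oplus\cdots\big)\Big).
\]
\end{thm}

\subsection{The semistable cohomological Hall algebra}\label{CoHA}

In this subsection $Q$ is acyclic, and $\vartheta\in\Hom(N,\Z)$ is such that $B$ vanishes on $\vartheta^\perp$. For $\vartheta(e)=0$, let $\cH_e=H^*_{\GL_e}(\Rep_e^{\vartheta\text{-ss}},\Q)$.

Let $I_e=\{(v,j):v\in Q_0,\ 1\le j\le e_v\}$. The \textbf{abelianized quiver} $Q^e$ has vertex set $I_e$ and $a_{vv'}$ arrows from $(v,j)$ to $(v',j')$. It inherits $\vartheta$ and carries an action of $\fS_e$. Write $a(K,K')$ for the number of its arrows from $K$ to $K'$, where $K,K'\subset I_e$. We have $H^*_{\GL_e}(\Rep_e)=\Q[u_i:i\in I_e]^{\fS_e}$ with $\deg u_i=2$. For $K\subset I_e$, let $\epsilon_K$ be the product of $u_j-u_i$ over all arrows $i\to j$ with $i\in K$ and $j\notin K$. Let $\Delta_K$ be the product over $v\in Q_0$ of the Vandermonde determinants in the variables of $K$ lying over $v$.

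Suppose $K$ has dimension vector $e'$, and let $f'$ and $f''$ be symmetric polynomials in the variables of $K$ and of $K^c$ respectively. By \cite[Thm.~2]{KS}, their Hall product is, up to a nonzero constant,
\begin{equation}\label{shuffle}
f'*f''=\Delta_{I_e}^{-1}\Alt\big(\Delta_Kf'\cdot\Delta_{K^c}f''\cdot\epsilon_K\big),
\end{equation}
where $\Alt$ is antisymmetrization over $\fS_e$. We need two known facts.

\begin{enumerate}
\item[(H1)] The Harder-Narasimhan stratification of $\Rep_e$ is equivariantly perfect, and $\cH_e$ is the quotient of $\Q[u_i]^{\fS_e}$ by the span of the products \eqref{shuffle} with $\vartheta(e')>0$. See \cite{Rei1} and \cite[Thms.~5.1 and 8.1]{FR}.
\item[(H2)] The maps to the coarse moduli spaces induce a perverse filtration on $\cH=\bigoplus_e\cH_e$, which is compatible with the product. Its first step in $\cH_e$ is $\IH^*(\cM_e^\vartheta)$ if $\cM_e^\vartheta$ has a stable point, and is zero otherwise. Put $u=\sum_{i\in I_e}u_i$. The algebra $\gr\cH$ is freely generated by the spaces $\IH^*(\cM^\vartheta_e)[u]$, for those $e$ with a stable point, subject only to the relations
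\[
y*y'=(-1)^{\chi(e,e')}\,y'*y\qquad(y\in\gr\cH_e,\ y'\in\gr\cH_{e'}).
\]
This is the PBW theorem \cite[Thm.~C and \S6]{DMei}. Its sign rule takes this form because $\cH_e$ lies in even degrees.
\end{enumerate}

\section{Scattering diagrams over $\lambda$-rings}\label{ScatSect}

\subsection{Coefficient rings}

A \textbf{coefficient ring} is a commutative $\Q(t)$-algebra $R$ with ring endomorphisms $\psi_k$, $k\geq1$, such that
\[
\psi_1=\mathrm{id},\qquad\psi_k\psi_l=\psi_{kl},\qquad\psi_k(t)=(-1)^{k-1}t^k.
\]
Let $\Sigma\subset\fS_k$ be a Young subgroup, and let $U=\bigoplus U_i\otimes\LL^{i/2}$, where the $U_i$ are rational representations of $\Sigma$. Write $\tr(\sigma|U)=\sum_i\tr(\sigma|U_i)t^i$ and $\dim_tU=\tr(1|U)$. For $a_1,\dots,a_k\in R$ constant on the orbits of $\Sigma$, define
\begin{equation}\label{bracket}
\langle U;a_1,\dots,a_k\rangle_\Sigma=\frac1{|\Sigma|}\sum_{\sigma\in\Sigma}\tr(\sigma|U)\prod_{c}\psi_{|c|}(a_c).
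\end{equation}
The product is over the cycles $c$ of $\sigma$, and $a_c=a_i$ for any $i\in c$.

Let $\cC$ be $\cC_Q$, or the category of finite-dimensional graded vector spaces, possibly with an action of a split torus. The symmetry follows the Koszul rule. Form the Grothendieck ring of $\cC$ with respect to direct sums. It equals $K_0[t^{\pm1}]$, where $K_0$ is the degree zero part and $t=[\LL^{1/2}]$. It is a $\lambda$-ring \cite{Hei}, and its Adams operations make $(K_0\otimes\Q)((t^{-1}))$ a coefficient ring. The Frobenius character formula gives
\begin{equation}\label{Frob}
\big[(U\otimes A_1\otimes\dots\otimes A_k)^\Sigma\big]=\langle U;[A_1],\dots,[A_k]\rangle_\Sigma .
\end{equation}
Since $\cC$ is semisimple, an object of $\cC$ is determined up to isomorphism by its class.

\subsection{Background on scattering diagrams}\label{Background}

Consider the algebra of formal series $c_0+\sum_{n\in N^+}c_nz^n$ over a coefficient ring $R$, with $z^mz^n=t^{B(m,n)}z^{m+n}$. When the monomials which occur commute with each other, define
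\begin{equation}\label{Edef}
\EE\Big(\sum_na_nz^n\Big)=\exp\Big(\sum_n\sum_{k\geq1}\frac{(-1)^{k-1}\psi_k(a_n)}{k(t^k-t^{-k})}z^{kn}\Big).
\end{equation}
This is the plethystic exponential of $\sum a_nz^n/(t-t^{-1})$. In particular, $\EE(z^n)$ is the quantum dilogarithm $\Psi_t(z^n)$ of \cite{CM}. Every series with constant term $1$ supported on a ray has the form \eqref{Edef} for unique $a_n$.

Let $g$ be a series with constant term $1$. For each $x\in M_\R$, it factors uniquely as $g=g^x_+g^x_0g^x_-$, where the three factors have constant term $1$ and their other exponents satisfy $x(n)>0$, $x(n)=0$ and $x(n)<0$ respectively. The factors $g_0^x$ for general $x$ are the wall functions of a consistent scattering diagram, and every consistent diagram arises in this way up to equivalence \cite{WCS}, \cite[\S3]{Bri}.

We fix $D$ and discard all $z^n$ with $|n|>D$. Let $P=\{n\in N^+:|n|\le D\}$. Then $g_0^x$ depends only on the signs of $x$ on $P$. Say that $x'$ is \textbf{near} $x$ if $x'(m)$ has the same sign as $x(m)$ for all $m\in P\setminus x^\perp$. Uniqueness of the factorization gives
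\begin{equation}\label{local}
g_0^{x'}=(g_0^x)_0^{x'}\qquad\text{for $x'$ near $x$.}
\end{equation}
For $n\in P$, say that $x\in n^\perp$ is \textbf{$P$-general} if $P\cap x^\perp\subset\Q n$. In this case we define $\Omega^x_n\in R$ by $g_0^x=\EE(\sum_m\Omega_m^xz^m)$. The next lemma is standard \cite{WCS,MP}.

\begin{lem}\label{Attractor}
For $P$-general $x\in n^\perp$ near $p^*(n)$, the element $\Omega_n^*:=\Omega^x_n$ does not depend on $x$.
\end{lem}

\begin{proof}
Let $f=g_0^{p^*(n)}$. By \eqref{local} we have $f=f^x_+g_0^xf^x_-$, and all exponents $m$ in these factors satisfy $B(m,n)=0$. If $B(m,n)=0$ and $m+m'\in\Q n$, then $B(m,m')=0$, so $z^m$ and $z^{m'}$ commute. By the Baker-Campbell-Hausdorff formula, $\log g_0^x$ is therefore the part of $\log f$ supported on $\Q n$.
\end{proof}

The \textbf{attractor invariants} $\Omega^*_n$ can be prescribed arbitrarily, and they determine $g$. The resulting diagram is the consistent one with incoming walls $(n^\perp,\EE(\Omega^*_nz^n))$, cf.\ \cite[Prop.~3.3.2]{WCS} and \cite[Thm.~1.21]{GHKK}.

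\begin{eg}\label{HodgeDiagram}
Take the coefficient ring of $\cC_Q$, and let $g=\sum_d[\cA_d^0]z^d$. In the first part of Theorem \ref{DMthm}, group the factors according to the sign of their slope. This gives $g_0^\theta=\sum_{\theta(d)=0}[\cA_d^\theta]z^d$. The second part then says that $\Omega^\theta_d=[\cP^\theta_d]$ for general $\theta$. By Lemma \ref{Attractor}, the object $\cP_d^*:=\cP_d^\theta$ for general $\theta$ near $p^*(d)$ is well defined up to isomorphism. Hence so is $\BPS_d^*=\Phi_W(\cP_d^*)$.
\end{eg}

\subsection{Genteel potentials}\label{GenteelSect}

In \cite{CM}, the pair $(Q,W)$ is called genteel if the only incoming walls of its Hall algebra scattering diagram are the $e_i^\perp$. This means that if $n$ is not a multiple of any $e_i$, and $\theta\in n^\perp$ is general and near $p^*(n)$, then the Jacobi algebra has no $\theta$-semistable module of dimension $n$. The sheaf $\varphi_W\mathcal{IC}_n^\theta$ is supported on the image of the set of such modules \cite[Thm.~A]{DMei}. If $Q$ has no loops, then also $\mathcal{IC}^\theta_{ke_i}=0$ for $k\geq2$. So genteelness implies that $\BPS_n^*=0$ for $n\notin\{e_i\}$.

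Mou \cite{Mou} showed that a green-to-red sequence gives genteelness after integration. We need the statement before integration, which we prove with the same tool, namely tilting.

\begin{prop}\label{Green}
Suppose that $Q$ has no loops or $2$-cycles and admits a green-to-red sequence, and that $W$ is non-degenerate. Then $(Q,W)$ is genteel for nilpotent modules.
\end{prop}

\begin{proof}
Call a nilpotent module $E$ of dimension $d$ \emph{incoming} if it is not simple, it is $p^*(d)$-semistable, and it is $\theta$-stable for some $\theta$. By passing to stable factors, it suffices to show that there is no incoming module. Suppose that $E$ is one, and fix a vertex $k$. Put $\alpha=\sum_ja_{jk}d_j$ and $\beta=\sum_ja_{kj}d_j$, so that $p^*(d)(e_k)=\alpha-\beta$.

The nilpotent modules form the heart of a $3$-Calabi-Yau category with Euler form $B$. By \cite{KY}, the two tilts $\langle S_k^\perp,S_k[-1]\rangle$ and $\langle S_k[1],{}^\perp S_k\rangle$ at the simple module $S_k$ are both equivalent to the category of nilpotent modules for the mutation $\mu_k(Q,W)$. The simple objects of the first have classes $-e_k$ and $e_j+a_{kj}e_k$ for $j\ne k$. Those of the second have classes $-e_k$ and $e_j+a_{jk}e_k$.

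Since $d\notin\Q e_k$, we may perturb $\theta$ within $d^\perp$ so that $\theta(e_k)\neq0$. The module $E$ is stable for $\theta_s=p^*(d)+s\theta$ for all $s>0$, and $\theta_s(e_k)$ has a constant nonzero sign for small $s$. Suppose this sign is positive. Then $\alpha\geq\beta$ and $\Hom(S_k,E)=0$, so $E$ lies in the first tilt. A subobject $F$ of $E$ in that tilt has $H^0(F)\subset E$, and $H^1(F)$ is a sum of copies of $S_k$. Hence $\theta_s(F)<0$ unless $F$ is $0$ or $E$. So $E$ is $\theta_s$-stable in the tilt, and letting $s\to0$ shows that it is $p^*(d)$-semistable there. If the sign is negative, then $\alpha\le\beta$ and we argue dually in the second tilt. In both cases the new dimension vector is
\begin{equation}\label{minrule}
d'_k=\min(\alpha,\beta)-d_k,\qquad d'_j=d_j\quad(j\neq k).
\end{equation}
This rule is involutive, fixes $e_j$ for $j\ne k$, and negates $e_k$. So $d'$ is not a basis vector, and $E$ is incoming for $\mu_k(Q,W)$. By induction, $d$ remains non-negative under every sequence of the moves \eqref{minrule}.

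Now consider the cluster algebra of $Q$ with initial variables $A_i$ and principal coefficients $X_i$. Let $v$ be the monomial valuation with $v(A_i)=d_i$ and $v(X_i)=0$. Cluster variables are subtraction-free expressions, so their valuations mutate by \eqref{minrule} and are all non-negative. At the end of a green-to-red sequence, the $g$-vectors are the negatives of the initial ones \cite{Mul}. Since $F$-polynomials have constant term $1$ \cite{DWZ}, for each $i$ some cluster variable contains the monomial $A_i^{-1}$. Its valuation is at most $-d_i$. Hence $d=0$, a contradiction.
\end{proof}

\section{Scattering diagrams in terms of toric varieties}\label{TropSect}

\subsection{Tropical disks}

Call a pair $(x,n)\in M_\R\times N^+$ \textbf{admissible} if
\[
\{m\in N:x(m)=B(m,n)=0\}=N\cap\Q n.
\]
For example, $(\theta,d)$ is admissible whenever $\theta\in d^\perp$ is general.

\begin{lem}\label{Admissible}
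Let $(x,n)$ be admissible, let $y=x+sp^*(n)$, and let $L=N\cap y^\perp$. Then $L$ has rank at most $2$. If its rank is $2$, then $B|_L\neq0$, and $(y,m)$ is admissible for all $m\in L\cap N^+$. The set $\fT_n(x)$ is finite.
\end{lem}

\begin{proof}
The kernel of $B(\cdot,n)$ on $L$ is $N\cap\Q n$. So $L$ has rank at most $2$, and if the rank is $2$, then $B|_L$ is nonzero and hence non-degenerate. The admissibility of $(y,m)$ follows. For $m\notin\Q n$, the function $s\mapsto x(m)+sB(m,n)$ vanishes at most once. So there are finitely many choices for the first vertex of a disk and for the charges of its branches. Finiteness follows by induction on $|n|$.
\end{proof}

\subsection{The toric variety of a vertex}\label{ToricSect}

Let $L\subset N$ be a saturated sublattice of rank $2$ with $B|_L\neq0$, and let $L^+=L\cap N^+$. Write $m\prec n$ if $B(m,n)>0$. This totally orders the rays of $L^+$.

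Let $\nn=(n_1,\dots,n_k)$ be a tuple in $L^+$ with sum $n$. Arrows of $Q_\nn$ go from larger rays to smaller ones, so $Q_\nn$ is acyclic. Its skew-symmetric form is the pullback of $B$. Let $\vartheta$ be the pullback of $-p^*(n)$. Then $\vartheta(e_i)$ is the number of arrows leaving $i$ minus the number entering $i$. The moduli space of $\vartheta$-semistable representations of $Q_\nn$ of dimension $(1,\dots,1)$ is the Proj of the ring spanned by monomials whose exponents form a flow with net outflow in $\Z_{\geq0}\vartheta$. It is therefore the variety $X_\nn$ of \S\ref{IntroMain}. These varieties are Fano \cite{AH}.

If $k\geq2$ and all the $n_i$ are parallel, then there are no arrows and no stable points. In this case we put $U_\nn=0$. In all other cases $Q_\nn$ is connected, and a representation with all arrows nonzero is stable. Indeed, a proper nonzero subrepresentation is a set of vertices which some arrow enters and no arrow leaves. We then put
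\[
U_\nn=\IH(X_\nn)_{\vir}\otimes\sgn.
\]
The group $\Aut(\nn)\subset\fS_k$ which permutes equal entries acts on $Q_\nn$, preserving a fixed numbering of each set of parallel arrows, and so it acts on $U_\nn$. The intersection cohomology of a projective toric variety is a sum of integral powers of $\LL$ \cite{Fie}, so \eqref{bracket} applies to $U_\nn$.

\subsection{Abelianization}\label{AbSect}

Let $Q$ and $\vartheta$ be as in \S\ref{CoHA}. For $e\in N^+\cap\vartheta^\perp$, let $X_e$ be the toric moduli space of $\vartheta$-semistable representations of $Q^e$ of dimension $(1,\dots,1)$. Put
\[
\omega_e=\dim_t\big(\IH(X_e)_{\vir}\otimes\sgn\big)^{\fS_e}
\]
if $X_e$ has a stable point, and $\omega_e=0$ otherwise.

\begin{lem}\label{Abelian}
Let $g=\prod_{v\in Q_0}\EE(z^{e_v})$, ordered so that the head of each arrow comes before its tail. Then $g_0^\vartheta=\EE(\sum_e\omega_ez^e)$.
\end{lem}

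\begin{proof}
Give a class in $H^i_{\GL_e}$ the \emph{normalized degree} $i+\chi(e,e)$, and record a class of normalized degree $j$ by the monomial $t^{-j}z^e$. Expanding the quantum dilogarithms gives
\[
g=\sum_et^{-\chi(e,e)}\prod_{v}\prod_{j=1}^{e_v}(1-t^{-2j})^{-1}z^e,
\]
which is the generating series of the spaces $H^*_{\GL_e}(\Rep_e)$. By the perfection in (H1), $g_0^\vartheta$ is then the generating series of $\cH$.

Let $\cH^{\mathrm{ab}}_e$ be the component of dimension $(1,\dots,1)$ in the semistable algebra of $Q^e$. We first show that
\begin{equation}\label{ab}
\cH_e\cong(\cH_e^{\mathrm{ab}}\otimes\sgn)^{\fS_e}.
\end{equation}
By (H1) for $Q^e$, we have $\cH_e^{\mathrm{ab}}=\Q[u_i]/J$, where $J$ is generated by the $\epsilon_K$ with $\vartheta(K)>0$. Multiplication by $\Delta_{I_e}$ identifies $\Q[u_i]^{\fS_e}$ with the anti-invariant polynomials. The anti-invariant part of $J$ is spanned by the elements $\Alt(f\epsilon_K)$. The stabilizer of $K$ fixes $\epsilon_K$, so we may take $f$ to be anti-invariant under this stabilizer. Then $f$ is a sum of terms $\Delta_Kf'\cdot\Delta_{K^c}f''$, and \eqref{ab} follows from \eqref{shuffle} and (H1) for $Q$. The polynomial $\Delta_{I_e}$ has degree $\sum_v(e_v^2-e_v)$, which is $\chi(e,e)$ minus the corresponding value for $Q^e$. So \eqref{ab} preserves normalized degrees.

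Next we apply (H2) to $Q^e$. This is allowed because the skew-symmetric form of $Q^e$ is pulled back from that of $Q$. Multiplication gives an isomorphism
\begin{equation}\label{thin}
\bigoplus_{\{K_1,\dots,K_s\}}\ \bigotimes_{j=1}^s\IH^*(X_{K_j})[u]\xrightarrow{\ \sim\ }\gr\cH_e^{\mathrm{ab}}.
\end{equation}
Here $X_K$ is the moduli space for the full subquiver on $K$, so $X_K\cong X_f$ if $K$ has dimension vector $f$. The sum is over set partitions of $I_e$ such that $\vartheta(K_j)=0$ and $X_{K_j}$ has a stable point for every $j$. Since $a(K_i,K_j)=a(K_j,K_i)$, normalized degrees are additive in \eqref{thin}.

The group $\fS_e$ acts by automorphisms of $Q^e$ which preserve $\vartheta$. It therefore respects the product, the perverse filtration, the classes $u$, and the identification of the first step of the filtration with intersection cohomology. Thus it permutes the summands of \eqref{thin}. Their orbits correspond to multisets of dimension vectors with sum $e$, and their stabilizers are products of wreath products.

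Let $Y_f=(\IH^*(X_f)\otimes\sgn)^{\fS_f}[u]$. Consider an involution in $\fS_e$ which exchanges two blocks $K,K'$ of dimension vector $f$ and fixes everything else. Its sign is $(-1)^{|f|}$. By (H2), putting the two factors back in their original order contributes the sign $(-1)^{a(K,K')}$. The product of these signs is $(-1)^{\chi(f,f)}$. So in $(\gr\cH_e^{\mathrm{ab}}\otimes\sgn)^{\fS_e}$, a collection of $r$ blocks of dimension vector $f$ contributes the ordinary symmetric power $\Sym^rY_f$ if $\chi(f,f)$ is even, and the ordinary exterior power $\bigwedge^rY_f$ if $\chi(f,f)$ is odd.

A class $u^jy\in Y_f$ with $y\in\IH^i(X_f)$ has normalized degree $(i-\dim X_f)+2j+1$. Since $i$ is even, this has the parity of $\chi(f,f)$. So $\cH$ has the generating series of the free supercommutative algebra on $\bigoplus_fY_f$. By Poincar\'e duality, the series of $Y_f$ is $\omega_f(t^{-1}+t^{-3}+\cdots)z^f=\omega_fz^f/(t-t^{-1})$. The lemma follows.
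\end{proof}

\subsection{The vertex formula}\label{VertexSect}

We return to the setting of \S\ref{ToricSect}. For a family $a=(a_n)_{n\in L^+}$ in a coefficient ring and a ray $\rho$ of $L^+$, write $\EE_\rho(a)=\EE(\sum_{n\in\rho}a_nz^n)$.

\begin{thm}\label{Vertex}
Define a family $b$ by
\[
\prod_{\rho\text{ increasing}}\EE_\rho(a)=\prod_{\rho\text{ decreasing}}\EE_\rho(b).
\]
Then for each $d\in L^+$,
\begin{equation}\label{VertexEq}
b_d=\sum_{\nn}\langle U_\nn;a_{n_1},\dots,a_{n_k}\rangle_{\Aut(\nn)},
\end{equation}
where the sum is over multisets $\nn$ in $L^+$ with sum $d$. The term with $k=1$ is $a_d$.
\end{thm}

\begin{proof}
Take $D=|d|$. Both sides of \eqref{VertexEq} commute with homomorphisms of coefficient rings. So we may assume that $R=\Q(t)[\pp_{n,j}:n\in L\cap P,\ j\geq1]$, with $\psi_k\pp_{n,j}=\pp_{n,jk}$ and $a_n=\pp_{n,1}$. If $\pp_{n,j}$ is given degree $jn$, then both sides are homogeneous of degree $d$, so they involve only $j\le D$. The first $D$ power sums in $D$ variables are algebraically independent. Hence it suffices to treat the case
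\[
a_n=\xi_{n,1}+\dots+\xi_{n,D},
\]
where the $\xi_{n,i}$ are indeterminates with $\psi_k\xi_{n,i}=\xi_{n,i}^k$.

Let $\widetilde Q$ be the acyclic quiver with vertices $(n,i)$, for $n\in L\cap P$ and $1\le i\le D$, and with $\max(B(n',n),0)$ arrows from $(n,i)$ to $(n',i')$. Let $\nu$ be the linear map sending the vertex $(n,i)$ to $n$. The skew-symmetric form of $\widetilde Q$ is $\nu^*B$, so $z^e\mapsto\xi^ez^{\nu(e)}$ is an algebra homomorphism. It commutes with $\EE$. It takes the series $g$ of Lemma \ref{Abelian} for $\widetilde Q$ to the increasing product of the $\EE_\rho(a)$.

The functional $-p^*(d)$ is positive on the rays above $d$ and negative on the rays below $d$. So the factor $\EE_\rho(b)$ with $d\in\rho$ is the middle factor of this product with respect to $-p^*(d)$. It is therefore the image of $g_0^\vartheta$, where $\vartheta=-p^*(d)\circ\nu$. The form $\nu^*B$ vanishes on $\vartheta^\perp=\nu^{-1}(\Q d)$, so Lemma \ref{Abelian} applies and gives
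\[
b_d=\sum_{\nu(e)=d}\omega_e\,\xi^e.
\]

Given $e$, let $\nn$ be the multiset containing $\sum_ie_{(n,i)}$ copies of each $n$. Then $\widetilde Q^e=Q_\nn$ and $X_e=X_\nn$. Moreover $\fS_e\subset\Aut(\nn)$ and $\omega_e=\dim_tU_\nn^{\fS_e}$. On the right side of \eqref{VertexEq}, the monomial $\xi^e$ occurs only in the term for this $\nn$. By \eqref{Frob}, that term is the torus character of $(U_\nn\otimes(\Q^D)^{\otimes k})^{\Aut(\nn)}$, where the $j$-th factor $\Q^D$ has weights $\xi_{n_j,1},\dots,\xi_{n_j,D}$. The $\xi^e$-weight space of $(\Q^D)^{\otimes k}$ is the permutation representation on $\Aut(\nn)/\fS_e$. So the coefficient of $\xi^e$ is $\dim_tU_\nn^{\fS_e}=\omega_e$, as required.
\end{proof}

\subsection{The main theorem}\label{MainSect}

Let $g$ be any series as in \S\ref{Background}, and let $(x,n)$ be admissible. Define the \textbf{multiplicity} of $h\in\fT_n(x)$ to be $\Omega_n^*$ if $h$ is a leg, and otherwise to be
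\[
\Mult(h)=\langle U_\nn;\Mult(h_1),\dots,\Mult(h_k)\rangle_{\Sigma(h)}.
\]
Lemma \ref{Admissible} ensures that every vertex is of the kind studied in \S\ref{ToricSect}.

\begin{thm}\label{TropScat}
For every coefficient ring, every $g$, and every general $\theta\in d^\perp$,
\[
\Omega_d^\theta=\sum_{h\in\fT_d(\theta)}\Mult(h).
\]
\end{thm}

\begin{proof}
Take $D=|d|$. If $(x,n)$ is admissible and $n\in P$, then $x+sp^*(n)$ is $P$-general for all but finitely many $s$. So we may define $\Omega_n^{x\pm}=\Omega_n^{x\pm\varepsilon p^*(n)}$ for small $\varepsilon>0$. We prove by induction on $|n|$ that
\begin{equation}\label{induct}
\Omega_n^{x+}=\sum_{h\in\fT_n(x)}\Mult(h)
\end{equation}
for all such pairs. This suffices, because $\Omega_d^{\theta+}=\Omega_d^\theta$.

Follow the half-line $x+sp^*(n)$, $s>0$. The invariant $\Omega_n$ begins at $\Omega^{x+}_n$. It ends at $\Omega_n^*$, which is the multiplicity of the leg. It can change only at the finitely many points $y$ which are not $P$-general. At such a point $L=N\cap y^\perp$ has rank $2$ and $B|_L\neq0$, by Lemma \ref{Admissible}.

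Write $g_0^y$ as an increasing product of series supported on the rays of $L^+$. For $m\in L^+$, the functional $p^*(m)$ is positive on the rays below $m$ and negative on the rays above $m$. So the factor on the ray of $m$ is $(g_0^y)_0^{p^*(m)}$, which equals $g_0^{y+\varepsilon p^*(m)}$ by \eqref{local}. The same reasoning applies to the decreasing product and $-p^*(m)$. Thus
\[
\prod_{\rho\text{ increasing}}\EE_\rho(\Omega^{y+})=g_0^y=\prod_{\rho\text{ decreasing}}\EE_\rho(\Omega^{y-}).
\]
Theorem \ref{Vertex} now gives
\[
\Omega_n^{y-}-\Omega_n^{y+}=\sum_\nn\langle U_\nn;\Omega^{y+}_{n_1},\dots,\Omega^{y+}_{n_k}\rangle_{\Aut(\nn)},
\]
where the $n_i\in L^+$ sum to $n$ and are not all parallel.

Each pair $(y,n_i)$ is admissible and has $|n_i|<|n|$, so we may substitute \eqref{induct} for $\Omega^{y+}_{n_i}$. The $\psi_j$ are additive, so the term of \eqref{bracket} indexed by $\sigma$ expands into a sum over the tuples $(h_1,\dots,h_k)\in\prod_i\fT_{n_i}(y)$ fixed by $\sigma$. An $\Aut(\nn)$-orbit of tuples is a disk $h$, and its stabilizer is $\Sigma(h)$. Collecting the terms by orbits, we find that $\Omega_n^{y-}-\Omega_n^{y+}$ is the sum of $\Mult(h)$ over the disks $h\in\fT_n(x)$ with first vertex $y$. Summing over $y$ proves \eqref{induct}.
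\end{proof}

For a disk $h$, define an object $\cP(h)$ of $\cC_Q$ by the recursion \eqref{Hh}, with $\cP_n^*$ attached to each leg of charge $n$.

\begin{thm}[Main result]\label{MainSheaf}
For every quiver $Q$, every $d\in N^+$ and every general $\theta\in d^\perp$, there is an isomorphism of pure complexes of Hodge modules on $\cM_d^0$,
\[
\pi_*\mathcal{IC}_d^\theta\cong\bigoplus_{h\in\fT_d(\theta)}\cP(h).
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{TropScat} to the diagram of Example \ref{HodgeDiagram}. By \eqref{Frob} and induction, $\Mult(h)=[\cP(h)]$. So the two sides are objects of the semisimple category $\cC_Q$ with the same class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainIntro} and Corollary \ref{Summand}]
The functor $\Phi_W$ is $\Q$-linear and symmetric monoidal, and it commutes with $\LL^{1/2}$. So it takes $\cP(h)$ to $H(h)$. The theorem follows from Theorem \ref{MainSheaf}, \eqref{PhiP} and Lemma \ref{Admissible}.

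For the corollary, the disks which are not simple give a complement to $T_d^\theta$. This complement vanishes if $\BPS^*_n=0$ for all $n\notin\{e_i\}$. Conversely, for $d\notin\{e_i\}$ it contains $\BPS_d^*$ as the contribution of the leg. The last two assertions were shown in \S\ref{GenteelSect}.
\end{proof}

\begin{eg}
Suppose that a vertex has one branch $h_0$ and $k$ equal branches $h_1$, whose charges pair to $\pm c$ with $c>0$. Then $X_\nn=(\PP^{c-1})^k$. Up to a Tate twist, $H(h)$ is the product of $H(h_0)$ with the $k$-th graded exterior power of $H^*(\PP^{c-1})\otimes H(h_1)$. This is the Fock space in the semi-primitive wall-crossing formula of \cite{DeMo}.
\end{eg}

\begin{eg}
Let $Q$ be the Kronecker quiver with $m$ arrows, let $d=(2,2)$, and let $\theta=-p^*(d)$. There is one simple disk. It has four legs, which meet at the origin, and $X_\nn$ is the join of two copies of the Segre variety $\PP^{m-1}\times\PP^{m-1}$.

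For $m=1$ this is $\PP^1$. The group $\fS_2\times\fS_2$ acts trivially on its cohomology, so $\BPS_d^\theta=0$. In \eqref{CMformula}, this vanishing takes a cancellation between four weight vectors and a double cover. For $m=3$, the four group elements have ungraded traces $54$, $18$, $18$ and $6$ on $\IH^*(X_\nn)$. So $\BPS_d^\theta$ has dimension $(54-18-18+6)/4=6$, in agreement with $\cM_d^\theta\cong\PP^5$.
\end{eg}

\subsection{Refined tropical counts as characters}\label{CharSect}

Let $A=(A_i)_{i\in Q_0}$ be vector spaces in degree zero. For a simple disk $h$, define $H(h;A)$ by \eqref{Hh}, with $A_i$ attached to each leg of charge $e_i$. This is a polynomial functor, homogeneous of degree $d_i$ in $A_i$. By Schur-Weyl duality there is a graded representation $\TT_d^\theta$ of $\fS_d$, unique up to isomorphism, with
\begin{equation}\label{SW}
\bigoplus_{h\in\fT_d(\theta)\text{ simple}}H(h;A)\cong\Big(\TT_d^\theta\otimes\sgn\otimes\bigotimes_iA_i^{\otimes d_i}\Big)^{\fS_d}
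\end{equation}
naturally in $A$. As a graded space, it is the sum of $\bigotimes_V\IH(X_{\nn(V)})_{\vir}$ over simple disks with numbered legs, where $\nn(V)$ lists the charges of the branches at $V$. Taking $A_i=\Q$ gives $T_d^\theta$. Write $\tau(\ww)$ for the graded trace on $\TT_d^\theta$ of a permutation of cycle type $\ww$. Write $\sgn(\ww)$ for the sign of this permutation and $l(\ww)$ for its number of cycles.

\begin{prop}\label{CharProp}
For every $\ww$ with $\sum w_{ij}e_i=d$,
\[
\frac{N^{\trop}_\ww(\theta)}{\prod_{i,j}[w_{ij}]_t}=\sum_{k\,\mid\,\gcd(\ww)}(-1)^{k-1}\,\sgn(\ww)\,\sgn(\ww/k)\,\frac{k^{l(\ww)-1}}{[k]_t}\,\psi_k\big(\tau(\ww/k)\big).
\]
\end{prop}

\begin{proof}
Take $R=\Q(t)[\pp_{i,j}]$, where $\pp_{i,j}$ is the $j$-th power sum in the $i$-th of $|Q_0|$ alphabets. Consider the diagram with $\Omega^*_{e_i}=\pp_{i,1}$ and all other attractor invariants zero. Put $\pp_\ww=\prod\pp_{i,w_{ij}}$ and $c_\ww=|\Aut(\ww)|\prod w_{ij}$. By Theorem \ref{TropScat} and \eqref{Frob}, $\Omega_d^\theta$ is the character of the functor \eqref{SW}. That is,
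\[
\Omega_d^\theta=\sum_\ww\sgn(\ww)\,\tau(\ww)\,\pp_\ww/c_\ww .
\]
On the other hand, \cite[Thm.~4.4]{CM} computes $\log g_0^\theta$ as a sum over perturbed trivalent disks. Each disk is weighted by $1/|\Aut(\ww)|$ times the iterated commutator of the corresponding terms of the series $\log\EE(\pp_{i,1}z^{e_i})$. Since $[z^m,z^n]=(t-t^{-1})[B(m,n)]_tz^{m+n}$, the coefficient of $\pp_\ww z^d$ in $\log g_0^\theta$ is
\[
\frac{\sgn(\ww)\,N^{\trop}_\ww(\theta)}{(t-t^{-1})\,c_\ww\prod_{i,j}[w_{ij}]_t}.
\]
Now compare with \eqref{Edef}, using $\psi_k\pp_{\ww/k}=\pp_\ww$ and $c_\ww=k^{l(\ww)}c_{\ww/k}$.
\end{proof}

Theorem \ref{CharIntro} is the case $\gcd(\ww)=1$.

\section{Lefschetz type and theta functions}\label{ThetaSect}

We now prove Theorem \ref{LefIntro}. Every integral skew-symmetric form on $N$ comes from a quiver, so \S\ref{TropSect} applies to any such form. View a finite-dimensional representation of $\mathfrak{sl}_2$ as a vector space graded by weight. A Laurent polynomial is of Lefschetz type exactly when it is the class of such a representation. The elements of $\mathfrak{sl}_2$ act by even operators, so they commute with the Koszul action of $\fS_k$ on tensor powers.

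\subsection{Wall functions}

The group $\Aut(\nn)$ preserves the ample class which the flow polytope defines on $X_\nn$. By the hard Lefschetz theorem for intersection cohomology, multiplication by this class extends uniquely to an action of $\mathfrak{sl}_2$ on $U_\nn$ whose weights are the degrees. By uniqueness, this action commutes with $\Aut(\nn)$.

Choose representations $A_n$ of $\mathfrak{sl}_2$ with $[A_n]=f_n$. The diagram in Theorem \ref{LefIntro} has attractor invariants $\Omega^*_n=f_n$. Define $H(h;A)$ by \eqref{Hh}, with $A_n$ attached to each leg of charge $n$. By induction on $h$, this is the space of invariants of a finite group acting on a representation of $\mathfrak{sl}_2$, so it is again such a representation. Its class is $\Mult(h)$ by \eqref{Frob}. Theorem \ref{TropScat} now shows that every $\Omega^\theta_d$ is of Lefschetz type.

\subsection{Broken lines}

See \cite[\S5]{CM} or \cite{DMan} for the definition of broken lines. We use only the following. Each segment of a broken line carries a monomial in the quantum torus of a lattice containing $N$, whose integral skew-symmetric form extends $B$ and is also denoted $B$. The first monomial has coefficient $1$. When the line bends at a wall with function $F$ supported on a ray $\rho$, a monomial $az^m$ is replaced by a term of $aF^{\pm1}z^mF^{\mp1}$, where the sign is that of $B(n,m)$ for $n\in\rho$. Each Laurent coefficient of a theta function is a finite sum of final coefficients of broken lines.

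Sums and products of polynomials of Lefschetz type are again of Lefschetz type. By the previous subsection, $F$ is a product of commuting factors $\EE([A]z^n)$, with $n\in\rho$ and $A$ a representation of $\mathfrak{sl}_2$. Adding an element of $\rho$ to $m$ does not change $B(n,m)$, so it suffices to treat one such factor.

Let $c=|B(n,m)|$, and let $V_c$ be the irreducible representation of dimension $c$. We have $F^{\pm1}z^mF^{\mp1}=\sum_kb_kz^{m+kn}$, where, by \eqref{Edef},
\[
\sum_{k\geq0}b_ky^k=\exp\Big(\sum_{k\geq1}\frac{(-1)^{k-1}}{k}\,\psi_k[A]\,\frac{t^{kc}-t^{-kc}}{t^k-t^{-k}}\,y^k\Big)
=\exp\Big(\sum_{k\geq1}\frac{(-1)^{(k-1)c}}{k}\,\psi_k[A\otimes V_c]\,y^k\Big).
\]
The second equality uses $\psi_k[c]_t=(-1)^{(k-1)(c-1)}[c]_{t^k}$. So $b_k$ is the class of the $k$-th graded symmetric power of $A\otimes V_c$ if $c$ is even, and of its $k$-th graded exterior power if $c$ is odd. Both are representations of $\mathfrak{sl}_2$. This completes the proof of Theorem \ref{LefIntro}, the cluster case being the one where $f_{e_i}=1$ and all other $f_n$ vanish. \qed

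\begin{thebibliography}{GHKK18}

\bibitem[AB22]{AB1} H.~Arg\"uz and P.~Bousseau, \emph{The flow tree formula for Donaldson-Thomas invariants of quivers with potentials}, Compos. Math. 158 (2022).

\bibitem[AB23]{AB2} H.~Arg\"uz and P.~Bousseau, \emph{Quivers, flow trees, and log curves}, arXiv:2302.02068.

\bibitem[AH99]{AH} K.~Altmann and L.~Hille, \emph{Strong exceptional sequences provided by quivers}, Algebr. Represent. Theory 2 (1999).

\bibitem[AP19]{AP} S.~Alexandrov and B.~Pioline, \emph{Attractor flow trees, BPS indices and quivers}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem[Bou20]{Bou} P.~Bousseau, \emph{The quantum tropical vertex}, Geom. Topol. 24 (2020).

\bibitem[Bri17]{Bri} T.~Bridgeland, \emph{Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. 4 (2017).

\bibitem[CM20]{CM} M.-W.~Cheung and T.~Mandel, \emph{Donaldson-Thomas invariants from tropical disks}, Selecta Math. 26 (2020), arXiv:1902.05393.

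\bibitem[Dav18]{Dav1} B.~Davison, \emph{Positivity for quantum cluster algebras}, Ann. of Math. 187 (2018).

\bibitem[Dav26]{Dav2} B.~Davison, \emph{BPS cohomology in geometry and representation theory}, arXiv:2601.08004.

\bibitem[DMa21]{DMan} B.~Davison and T.~Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021).

\bibitem[DMe20]{DMei} B.~Davison and S.~Meinhardt, \emph{Cohomological Donaldson-Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. 221 (2020).

\bibitem[DMo11]{DeMo} F.~Denef and G.~Moore, \emph{Split states, entropy enigmas, holes and halos}, J. High Energy Phys. 11 (2011), 129.

\bibitem[DWZ10]{DWZ} H.~Derksen, J.~Weyman and A.~Zelevinsky, \emph{Quivers with potentials and their representations II}, J. Amer. Math. Soc. 23 (2010).

\bibitem[ES89]{ES} G.~Ellingsrud and S.~A.~Str{\o}mme, \emph{On the Chow ring of a geometric quotient}, Ann. of Math. 130 (1989).

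\bibitem[Fie91]{Fie} K.-H.~Fieseler, \emph{Rational intersection cohomology of projective toric varieties}, J. Reine Angew. Math. 413 (1991).

\bibitem[FR18]{FR} H.~Franzen and M.~Reineke, \emph{Semistable Chow-Hall algebras of quivers and quantized Donaldson-Thomas invariants}, Algebra Number Theory 12 (2018).

\bibitem[FS15]{FS} S.~A.~Filippini and J.~Stoppa, \emph{Block-G\"ottsche invariants from wall-crossing}, Compos. Math. 151 (2015).

\bibitem[GHKK18]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Hei07]{Hei} F.~Heinloth, \emph{A note on functional equations for zeta functions with values in Chow motives}, Ann. Inst. Fourier 57 (2007).

\bibitem[KS11]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson-Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

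\bibitem[KS14]{WCS} M.~Kontsevich and Y.~Soibelman, \emph{Wall-crossing structures in Donaldson-Thomas invariants, integrable systems and mirror symmetry}, in Homological mirror symmetry and tropical geometry, Springer, 2014.

\bibitem[KY11]{KY} B.~Keller and D.~Yang, \emph{Derived equivalences from mutations of quivers with potential}, Adv. Math. 226 (2011).

\bibitem[LMY19]{LMY} N.~C.~Leung, Z.~N.~Ma and M.~B.~Young, \emph{Refined scattering diagrams and theta functions from asymptotic analysis of Maurer-Cartan equations}, arXiv:1902.05765.

\bibitem[Mou19]{Mou} L.~Mou, \emph{Scattering diagrams of quivers with potentials and mutations}, arXiv:1910.13714.

\bibitem[Moz22]{Moz} S.~Mozgovoy, \emph{Operadic approach to wall-crossing}, J. Algebra 596 (2022).

\bibitem[MP20]{MP} S.~Mozgovoy and B.~Pioline, \emph{Attractor invariants, brane tilings and crystals}, arXiv:2012.14358.

\bibitem[MPS11]{MPS} J.~Manschot, B.~Pioline and A.~Sen, \emph{Wall crossing from Boltzmann black hole halos}, J. High Energy Phys. 07 (2011), 059.

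\bibitem[Mul16]{Mul} G.~Muller, \emph{The existence of a maximal green sequence is not invariant under quiver mutation}, Electron. J. Combin. 23 (2016).

\bibitem[Rei03]{Rei1} M.~Reineke, \emph{The Harder-Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. 152 (2003).

\bibitem[Rei10]{Rei2} M.~Reineke, \emph{Poisson automorphisms and quiver moduli}, J. Inst. Math. Jussieu 9 (2010).

\bibitem[RSW12]{RSW} M.~Reineke, J.~Stoppa and T.~Weist, \emph{MPS degeneration formula for quiver moduli and refined GW/Kronecker correspondence}, Geom. Topol. 16 (2012).

\end{thebibliography}

\end{document}
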